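# A spectral expansion for periods over reductive subgroups and for relative trace formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be any connected reductive subgroup of a connected reductive group $G$ over a number field. We prove a fine spectral expansion for the period over $H$ of a Schwartz function, hence for the theta series of $G/H$. When $G=G_1\times G_1$ we do the same for the regularized period of the automorphic kernel, that is for the spectral side of the relative trace formula. Each cuspidal datum contributes finitely many integrals of residues of regularized periods of Eisenstein series, along contours which in general are not unitary. For products of general linear groups the expansion converges absolutely. In particular we get a fine spectral expansion of the Jacquet-Rallis trace formula for linear groups. The contours come from a growth criterion which we check by $L^2$-methods, so that nothing needs to be known about the $L$-functions of $G$.

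## 1. Introduction

### 1.1. Motivations

**1.1.1. The problem.** — Let $H\subset G$ be connected reductive groups over a number field $F$, and let $[G]=G(F)\backslash G(\mathbb A)$. Let $K_f$ be the automorphic kernel of a Schwartz function $f$ on $G(\mathbb A)$. The function
$$g\mapsto\int_{[H]}K_f(g,h)\,dh$$
is a theta series of $G/H$. Jacquet [Ja] asked for its spectral decomposition when $G/H$ is symmetric. The spectral side of a relative trace formula raises the same question for the integral of $K_f$ in both variables, which has to be regularized.

**1.1.2. Earlier work.** — Lapid [La] and Chaudouard [Ch] treated $\mathrm{GL}_n(E)/\mathrm{GL}_n(F)$ by means of the regularized periods of [JLR]. There the theta series are almost square-integrable and only unitary Eisenstein series occur. For most pairs $(G,H)$ they grow faster and non-unitary terms appear. Boisseau [Bo] found these terms for $\mathrm{GL}_n\subset\mathrm{GL}_n\times\mathrm{GL}_{n+1}$, using Rankin-Selberg unfolding and the classification [MW89]. Both [Ch] and [Bo] are steps towards the fine spectral expansion of the Jacquet-Rallis trace formula, which is left open in [Bo, § 1.1.2].

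The contributions of certain cuspidal data are computed in [BPCZ] for that formula, and in [Ch25] for the Guo-Jacquet formula of [CL]. The diagonal subgroup of $G_1\times G_1$ is Arthur's case [Ar82]. Regularized Plancherel formulas are known in rank one [Za, MV, Sa17] and for a Rankin-Selberg period on $\mathrm{PGL}_n$ [DJN]. For general $H$, Zydor [Zy22] regularized the period of an individual automorphic form.

### 1.2. Statement of the main result

**1.2.1. Two cases.** — Let $\eta$ be the restriction to $H(\mathbb A)$ of an automorphic form on a connected reductive group containing $H$. For instance $\eta$ can be a character, or a product of automorphic forms on $H$. We consider a function $u$ on $[G]$ of one of two kinds.

- **(P)** The function $u$ is a Schwartz function, for example $K_f(g,\cdot)$. We set $J(u)=\int_{[H]}u\eta$.
- **(K)** We have $G=G_1\times G_1$ and $u=K_f$ with $f\in\mathcal S(G_1(\mathbb A))$. Let $[H]_t$ be the compact exhaustion of § 4.1.1. Then $\int_{[H]_t}u\eta$ is asymptotic to a polynomial exponential in $t$. We let $J(u)$ be its constant term, that is the coefficient of $t^0e^{0t}$.

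**1.2.2. Spectral families.** — We fix a level. Let $V=\mathfrak a_0^*$ and let $W$ be the Weyl group of $G$. Let $\chi$ be a cuspidal datum of $G$ in case (P), and of $G_1$ in case (K). Langlands' decomposition of the $\chi$-component of $u$ is a finite sum
$$u_\chi=\sum_\gamma\int_{\Gamma_\gamma}u_\gamma(\lambda)\,d\lambda .\tag{1.2.2.1}$$
Here $\gamma=(P,\pi,w)$, where $P$ is a standard parabolic subgroup, $\pi$ is a discrete representation of $M_P$ belonging to $\chi$, and $w\in W$. Let $z_\pi$ be a cuspidal exponent of $\pi$ and let $c_P=|W|^{-1}|\mathcal P(M_P)|^{-1}$. For $\mu\in\mathfrak a_{P,\mathbb C}^*$ we set, in cases (P) and (K) respectively,
$$u_\gamma(w(z_\pi+\mu))=c_P\sum_\psi\langle u,E(\psi,-\bar\mu)\rangle\,E(\psi,\mu),$$
$$u_\gamma(w(z_\pi+\mu,-z_\pi-\mu))=c_P\sum_\psi E(I(\mu,f)\psi,\mu)\otimes\overline{E(\psi,-\bar\mu)},$$
where $\psi$ runs over an orthonormal basis of the induced space. Thus $u_\gamma$ is defined on an affine subspace $Z_\gamma\subset V_{\mathbb C}$. The contour $\Gamma_\gamma\subset Z_\gamma$ corresponds to imaginary $\mu$.

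**1.2.3. Relative characters.** — Let $\mathbf K$ be a good maximal compact subgroup of $G(\mathbb A)$. For $\mathbf K$-finite $u$ there is a Maass-Selberg relation (lemma 6.1.2.1)
$$\int_{[H]_t}u_\gamma(\lambda)\,\eta=\sum_\kappa\mathcal J_{\gamma,\kappa}(\lambda,t)\,e^{t\kappa(\lambda)}+O(e^{-at})\qquad\text{for all }a>0.\tag{1.2.3.1}$$
The sum is over finitely many affine functions $\kappa$ on $Z_\gamma$. The coefficients are meromorphic in $\lambda$ and polynomial in $t$. They are relative characters built on the regularized periods of the Eisenstein series and of their constant terms.

**1.2.4. Contours.** — In § 4.2.1 we define a finite $W$-stable set $\mathcal A_\chi$ of affine forms on $V_{\mathbb C}$. It consists of equations for the $Z_\gamma$, of some linear forms, and of *critical forms* which do not depend on $\chi$. For $\eta=1$ the critical forms are the conjugates of
$$\langle\lambda,x\rangle+\rho_G(x)-2\rho_H(x).$$
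Here $x$ runs over the edges of a subdivision of the positive chamber of $H$, and $\rho_G(x)$, $\rho_H(x)$ are the half-sums of the positive eigenvalues of $x$ on the two Lie algebras.

The *flats* are $V_{\mathbb C}$ and the non-empty intersections of the zero sets of these forms. A flat can be written $S=b_S+V_{S,\mathbb C}$ with $V_S\subset V$ and $b_S\perp V_S$. Its *contour* is
$$\Gamma_S=b_S+iV_S .$$
A *centered distribution* is a finite sum of rapidly decreasing distributions carried by such contours, transverse derivatives being allowed (see § 3.1.2). We fix $\varepsilon\in V$ in general position and denote by $\varepsilon_S$ its projection on $V_S$.

A *multiplier* is the Fourier-Laplace transform $m$ of a compactly supported distribution on $V$. Its $W$-average $m^G$ acts on $u_\chi$ by inserting $m^G(\lambda)$ in (1.2.2.1).

**1.2.5. Main theorem.**

**Theorem 1.2.5.1.** — *In both cases $J(u)=\sum_\chi J(u_\chi)$, and the sum converges absolutely. For every $\chi$ the following holds.*

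1. *There is a unique centered distribution $D_\chi=D_\chi(u)$ such that*
$$J(m^Gu_\chi)=D_\chi(m)$$
*for all multipliers $m$. In particular $J(u_\chi)=D_\chi(1)$. It is carried by the contours of the flats of $\mathcal A_\chi$ and depends continuously on $u$. In case (P), if $\eta$ is a character, then $D_\chi(R(h)u)=\eta(h)^{-1}D_\chi(u)$ for $h\in H(\mathbb A)$.*

2. *If $u$ is $\mathbf K$-finite, then for $b\in C_c^\infty(V_{\mathbb C})$*
$$D_\chi(b)=\sum_{S}\sum_\beta\ \lim_{s\to0^+}\int_{\Gamma_S}\mathcal J_{\chi,S,\beta}(\lambda+s\varepsilon_S)\,\partial^\beta b(\lambda)\,d\lambda .\tag{1.2.5.1}$$
*Here $S$ runs over the flats of $\mathcal A_\chi$ and $\partial^\beta$ over finitely many derivatives normal to $S$. The functions $\mathcal J_{\chi,S,\beta}$ are meromorphic on $S$. They are given by the iterated residues (6.2.1.2) of the relative characters $\mathcal J_{\gamma,\kappa}(\cdot,0)$ with $\kappa|_S=0$. Their poles on $\Gamma_S$ lie on smaller flats.*

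Since $D_\chi$ decreases rapidly, $J(u_\chi)$ is the absolutely convergent sum of the expressions (1.2.5.1) over a partition of unity by lattice translates.

Case (P) with $u=K_f(g,\cdot)$ answers Jacquet's question for every reductive $H$, symmetric or not. The case $H=G$ is a regularized Plancherel formula for products of automorphic forms in any rank.

### 1.3. General linear groups

**Theorem 1.3.1.1.** — *Let $G$ be a product of groups $\mathrm{Res}_{E/F}\mathrm{GL}_n$, with $H$ and $\eta$ arbitrary. Then $\mathcal A_\chi$ can be taken independent of $\chi$, and for every $u$*
$$J(u)=\sum_\chi\sum_S\int_{\Gamma_S+0\varepsilon}\mathcal J_{\chi,S,0}(\lambda)\,d\lambda .$$
*The integrals are boundary values in the sense of § 3.1.2. Each $\mathcal J_{\chi,S,\beta}$ is the quotient of a Schwartz function on $\Gamma_S$ by a product of affine forms independent of $\chi$. These Schwartz functions are absolutely summable over $\chi$ in the Schwartz space and depend continuously on $u$.*

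**Corollary 1.3.1.2.** — *Let $I=\sum_\chi I_\chi$ be the Jacquet-Rallis distribution for linear groups of [Zy20, BPCZ]. For the corresponding triple $(G,H,\eta)$ we have $I_\chi(f)=J(K_{f,\chi})$. Hence theorem 1.3.1.1 is a fine spectral expansion of $I(f)$, for all Schwartz functions and all cuspidal data.*

We do not evaluate the residues in terms of $L$-values and we do not decide which of them vanish. In this respect [Ch] and [Bo] are more explicit for the spaces they treat. For general $G$, the sum over $\chi$ has to be taken after the integrals. The geometric side is not discussed.

### 1.4. About the proof

A direct shift of contours in (1.2.2.1) meets infinitely many poles, in regions where Eisenstein series are not controlled. We therefore locate the contours first. We study the function
$$U(X)=J(e_X^Gu_\chi),\qquad e_X(\lambda)=e^{\langle\lambda,X\rangle}.$$
Let $p_S$ be the product of the forms of $\mathcal A_\chi$ which do not vanish on $S$. Proposition 3.2.2.1 shows that $U$ comes from a centered distribution if, for each flat $S$, the derivatives of $p_S(\partial)^kU$ grow polynomially *along the subspace $V_S$*.

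Two facts give this bound. First, for $X\in V_S$ the multiplier $p_S^ke_X$ has polynomial size on the unitary spectrum, so that $L^2$-estimates apply. Second, $p_S$ removes each direction of divergence of the period unless this direction is orthogonal to $X$, and then a support argument shows that it is harmless. Once $D_\chi$ is known to exist, a shift of contours computes it, and uniqueness forces the unwanted residues to cancel.

Multipliers go back to Langlands [Lan] and were applied to the trace formula by Arthur [Ar82]. Contours through the point of a flat nearest to the origin are those of [Lan] and of Heckman-Opdam [HO]. Removing exponents by an invariant operator is the regularization of [KR] and [MV]. The subdivision of § 4.1 is a variant of the fans of [Sa16] and [Zy22].

### 1.5. Organization of the paper

Section 2 lists the results we use and constructs the action of multipliers. Section 3 proves the criterion. Section 4 expresses truncated periods through constant terms and proves the support property. Section 5 constructs $D_\chi$. Section 6 computes it and proves the results of subsection 1.3.

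## 2. Preliminaries

### 2.1. General notations

**2.1.1.** We use the notations of [Ch, section 2]. We identify $V$ with $\mathfrak a_0$ by a $W$-invariant inner product, extended bilinearly to $V_{\mathbb C}$. Parabolic subgroups are standard. A vector is *dominant*, resp. *$Q$-dominant*, if it is non-negative on the simple roots of $G$, resp. of $M_Q$. For a function $m$ on $V_{\mathbb C}$, we denote by $m^Q$ its average over the Weyl group $W^Q$ of $M_Q$, and we set $m^\vee(\lambda)=m(-\lambda)$.

**2.1.2.** All functions have the fixed level. On $[G]_Q=M_Q(F)N_Q(\mathbb A)\backslash G(\mathbb A)$ we have a height $\|g\|\ge1$, and we set $|g|=1+\log\|g\|$. We have the Schwartz space $\mathcal S$, and the space $\mathcal T=\bigcup_N\mathcal T_N$, where $\mathcal T_N$ consists of the smooth functions all of whose right derivatives are $O(\|g\|^N)$. We write $\|\cdot\|_N$ for any continuous semi-norm on $\mathcal T_N$, and $(v,v')=\int vv'$. The constant term of $v$ along $P$ is $v_P$.

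For $Y\in\mathfrak a_Q$, let $e^Y\in A_Q^\infty$ be the corresponding element. We set
$$\tau_Yv(g)=e^{-\langle\rho_Q,Y\rangle}v(e^Yg),$$
and we denote by $\partial_Y$ the derivative of this action.

Let $\|u\|$ stand for some continuous semi-norm of $u$ in case (P), and of $f$ in case (K). We say that $u$ has *size* $T$ if $u$, resp. $f$, is supported in $|g|\le T$. Every $u$ is a sum of functions $u_T$ of size $T=1,2,\dots$ with $\|u_T\|\ll e^{-aT}\|u\|$ for all $a$.

### 2.2. Automorphic forms

**2.2.1. Reduction theory.** — For $w\in W$ and dominant $\xi$ we have
$$\langle H_0(wg),\xi\rangle\le\langle wH_0(g),\xi\rangle+C|\xi| .\tag{2.2.1.1}$$
If $\psi$ is a function on $[G]_Q$ supported in $|g|\le R$, and $P\subset Q$, then on the support of $\psi_P$
$$\langle H_P,\xi\rangle\le CR|\xi|\qquad\text{for all }Q\text{-dominant }\xi\in\mathfrak a_P.\tag{2.2.1.2}$$
See [Ar78, § 5].

We also use approximation by constant terms [MW94, I.2.10]. Let $v$ be a function on $N_0(F)\backslash G(\mathbb A)$ whose derivatives at $ne^Y\omega$ are $O(e^{N|Y|})$, for $n\in N_0(\mathbb A)$, $Y$ dominant and $\omega$ in a compact set. Let $P$ be the maximal parabolic subgroup attached to a simple root $\alpha$. Then for every $a$
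$$(v-v_P)(ne^Y\omega)=O(e^{N|Y|-a\alpha(Y)}),\tag{2.2.1.3}$$
with a constant controlled by finitely many derivatives of $v$.

**2.2.2. Spectral theory.** — Let $P\subset Q$. Let $\Phi$ be the product of a cusp form on $[G]_P$ and of a smooth compactly supported function of $H_P$, and let $\theta_\Phi=\sum_{\delta\in P(F)\backslash Q(F)}\Phi(\delta\,\cdot)$. Multipliers act on such $\Phi$, with $e_X$ acting by $\tau_{X_P}$. We use the following facts.

(a) A function in $\mathcal T([G]_Q)$ which is orthogonal to all $\theta_\Phi$ is zero [MW94, I.3.4].

(b) The $\mathbf K$-finite vectors of a discrete representation $\pi$ of $M_P$ are finite sums of derivatives, at points of $W^Pz_\pi$, of cuspidal Eisenstein series made holomorphic there by a product of affine forms. The vector $z_\pi$ is real, orthogonal to $\mathfrak a_P$, bounded independently of $\pi$, and $W^P$-conjugate to $-z_\pi$. Here the discrete spectrum is decomposed into irreducible subspaces according to cuspidal support. See [MW94, chapters V and VI].

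(c) For $W^Q$-invariant $m$, the map $\theta_\Phi\mapsto\theta_{m\Phi}$ has transpose $\theta_\Phi\mapsto\theta_{m^\vee\Phi}$. It acts by the scalar $m(z_\pi+\mu)$ on the component $(P,\pi,\mu)$ of $L^2([G]_Q)$ [MW94, III.2 and VI.2].

(d) The elliptic operator $\Delta=1-\Omega_G+2\Omega_{\mathbf K_\infty}$ is $\gg1+|\mu|^2$ on this component. If $\Lambda_\pi$ is the norm of the infinitesimal character, then $\sum_\pi(1+\Lambda_\pi)^{-j}<\infty$ for large $j$, the level being fixed [Mü02, § 6]. In particular each $\chi$ contains finitely many $\pi$.

(e) The smooth vectors of $L^2([G]_Q)$ embed continuously in some $\mathcal T_N$ [Be]. For any $j$ there are $j'$ and $g_1,g_2\in C_c^j(G(\mathbb A))$ such that $R(g_1)R(\Delta^{j'})+R(g_2)$ is the identity at the given level [Ar78, § 4].

(f) The projections on cuspidal data preserve $\mathcal S$ and $\mathcal T$. They commute with constant terms, and with multiplication by smooth compactly supported functions of $H_Q$ on $[G]_Q$. For some $N$ we have $\sum_\chi\|u_\chi\|_N\le\|u\|$. A constant term $\psi_P$ of a Schwartz function becomes Schwartz when multiplied by a smooth compactly supported function of $H_P$. See [BPCZ, §§ 2.4, 2.9 and 2.10].

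(g) The matrix coefficients of the global intertwining operators on $\mathbf K$-finite vectors are meromorphic functions of finite order [Mü00].

### 2.3. Multipliers

**2.3.1.** A multiplier is a finite sum of functions $q\cdot\int e_X\,d\mu(X)$, where $q$ is a polynomial and $\mu$ a compactly supported measure. Its *support* is that of the corresponding distribution on $V$. We speak of an *extended multiplier* if $\mu$ is only required to have finite exponential moments of all orders. An entire function which decreases rapidly on vertical strips is an extended multiplier.

**Lemma 2.3.1.1.** — *Let $m$ be a $W^Q$-invariant multiplier. There is a unique operator on $\mathcal T([G]_Q)$ such that $(mv,\theta_\Phi)=(v,\theta_{m^\vee\Phi})$ for all $\Phi$. It commutes with right translations, preserves $\mathcal S$, and maps each $\mathcal T_N$ continuously into some $\mathcal T_{N'}$.*

*This is an algebra action, in which $e_Y$ acts by $\tau_Y$ for $Y\in\mathfrak a_Q$. For $P\subset Q$ we have $(mv)_P=m(v_P)$. If $\Omega\subset\mathfrak a_P$ is open and $v_P$ vanishes for $H_P\in\Omega+(\operatorname{supp}m)_P$, then $(mv)_P$ vanishes for $H_P\in\Omega$.*

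**Proof.** — Uniqueness and the second paragraph follow from 2.2.2 (a), for any $v$ for which $mv$ exists. By (c) and (d), the operator exists and is continuous on the smooth vectors of $L^2$.

Let us show that $m\varphi\in\mathcal S$ for $\varphi\in\mathcal S$. Let $g$ be far out in a Siegel set. Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ is supported in $|\cdot|\le\delta|g|$ for a small fixed $\delta$, and the Sobolev norms of $\varphi_2$ are $O(e^{-a|g|})$ for all $a$. By (e), $m\varphi_2$ and its constant terms are $O(e^{-a|g|})$ at $g$ for all $a$.

If $|H_Q(g)|\gg|g|$, then $m\varphi_1(g)=0$ by (2.2.1.2) and the support property. Otherwise there is a simple root $\alpha$ of $M_Q$ such that $\alpha$ and the corresponding weight are both $\gg|g|$ at $H_0(g)$. Let $P\subset Q$ be the corresponding maximal parabolic subgroup. Then $(m\varphi_1)_P(g)=0$ for the same reason, and $m\varphi-(m\varphi)_P$ is negligible at $g$ by (2.2.1.3). The same applies to derivatives. So $m$ preserves $\mathcal S$, continuously by the closed graph theorem.

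For $v\in\mathcal T_N$ we define $mv$ as a continuous linear form on $\mathcal S$, by transposition of $m^\vee$. Its convolution with a function in $C_c^j$, for large $j$, is $O(\|g\|^{N'})$, where $N'$ depends only on $N$ and $m$. The identity in (e), applied to $v$ and its derivatives, shows that $mv\in\mathcal T_{N'}$, with continuous dependence. ∎

**Lemma 2.3.2.1.** — *There is $N$ such that, for all $j$ and all $W$-invariant multipliers $m$,*
$$mu_\chi=\sum_\gamma\int_{\Gamma_\gamma}m(\lambda)u_\gamma(\lambda)\,d\lambda,\qquad \|mu_\chi\|_N\le\|u\|\sup_{\gamma,\ \lambda\in\Gamma_\gamma}\frac{|m(\lambda)|}{(1+|\lambda|)^j},$$
*where $\|u\|$ depends neither on $m$ nor on $\chi$.*

For a $W$-invariant extended multiplier we define $mu_\chi$ by this formula. The same bound holds.

**Proof.** — In case (P) this follows from the Plancherel formula and from (c), (d), (e).

In case (K) the integral is the kernel of $BR(f)$, where $B$ is the spectral multiplier of $L^2([G_1])$ defined by $m$. By (e) it is a sum of two kernels of operators $R(g)BR(f')$, with $g$ fixed and $f'$ a derivative of $f$. The value of such a kernel at $(x,y)$ is $(K_g(x,\cdot),BK_{f'}(\cdot,y))$. The $L^2$-norm of $K_g(x,\cdot)$ and all Sobolev norms of $K_{f'}(\cdot,y)$ are bounded by a fixed power of the heights. This and (d) give the bound, derivatives in $x$ and $y$ being absorbed in $f$.

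Finally $m$ acts on $u_\gamma(\lambda)$ by $m(\lambda)$, by transposition of (c). The integrals converge weakly against $\mathcal S$, so the formula follows. ∎

## 3. Centered distributions

### 3.1. Definitions

**3.1.1. Flats.** — An *affine form* is a function $\langle\lambda,x\rangle+c$ with $x\in V\setminus\{0\}$ and $c\in\mathbb C$. Let $\mathcal A$ be a finite set of affine forms. For a flat $S$ we have defined $V_S$, $b_S$, $\Gamma_S$ and $p_S$. We set $\nu_S=\operatorname{Re}b_S$. Let $S(\lambda)$ be the smallest flat containing $\lambda$. Then
$$p_S(\lambda)\neq0\iff S\subset S(\lambda);\qquad p_S|_{S'}=0\ \text{ if }S\not\subset S';\qquad \nu_{S'}\perp V_S\ \text{ if }S\subset S'.\tag{3.1.1.1}$$

**3.1.2. Distributions.** — On $\nu+iV$ we normalize derivatives so that they agree with complex derivatives on holomorphic functions. A distribution $D$ on $\nu+iV$ is *rapid* if there is $n$ such that for all $j$
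$$|D(b)|\ll_j\max_{|\beta|\le n}\sup_\lambda\,(1+|\lambda|)^{-j}|\partial^\beta b(\lambda)| .$$
We set $\check D(X)=D(e_X)$. By Fourier inversion, the functions $e^{-\langle\nu,X\rangle}\check D(X)$ are exactly the smooth functions all of whose derivatives are $O((1+|X|)^N)$ for a single $N$.

A distribution on $V_{\mathbb C}$ is *centered* for $\mathcal A$ if it is a sum $\sum_SD_S$, with $D_S$ rapid on $\nu_S+iV$ and supported in $\Gamma_S$. It is *regular* if moreover we can take
$$D_S(b)=\sum_\beta\int_{\Gamma_S+0\varepsilon}F_{S,\beta}\,\partial^\beta b .$$
Here the sum is over finitely many monomials in derivatives along $V_S^\perp$, and $p_S^kF_{S,\beta}$ is a Schwartz function on $\Gamma_S$ for some $k$. The integral means that the tempered distribution $\lim_{s\to0^+}p_S(\lambda+s\varepsilon_S)^{-k}$ is applied to $p_S^kF_{S,\beta}\partial^\beta b$.

We call the $F_{S,\beta}$ the *densities*. They are determined by $D$, by descending induction on $\dim S$: once the larger flats are subtracted, they are read off at the general points of $\Gamma_S$. Centered or regular distributions remain so when $\mathcal A$ is enlarged.

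We shall often use that a distribution of finite order is killed by a high power of any function which vanishes on its support.

**Lemma 3.1.3.1.** — *A centered distribution $D$ is determined by $\check D$.*

**Proof.** — Suppose $D\neq0$. By (3.1.1.1), every point $\mu$ of its support lies on $\Gamma_{S(\mu)}$. Choose $\lambda$ in the support such that $S=S(\lambda)$ has maximal dimension. If $\mu$ is in the support and $p_S(\mu)\ne0$, then $S(\mu)=S$. So for large $k$, $p_S^kD$ is a non-zero tempered distribution on the single space $\nu_S+iV$. Its transform $p_S(\partial)^k\check D$ is therefore non-zero. ∎

### 3.2. A growth criterion

**Lemma 3.2.1.1.** — *Let $S\subset S'$ be flats. Let $p$ be a product of elements of $\mathcal A$ which do not vanish on $S'$, and let $g$ be a Schwartz function on $\Gamma_{S'}$ with values in a Fréchet space. If $k\ge\deg p$, then*
$$X\mapsto\int_{\Gamma_{S'}+0\varepsilon}p^{-1}p_S^k\,g\,e_X$$
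*decreases rapidly on $V_S$.*

**Proof.** — The factors of $p$ which are not cancelled by $p_S^k$ vanish on $S$, so they are invariant under $iV_S$. Moreover $|e_X|=1$ on $\Gamma_{S'}$. We integrate by parts along $iV_S$. ∎

**Proposition 3.2.2.1.** — *Let $U$ be a smooth function on $V$. Then $U=\check D$ for a centered distribution $D$ if and only if there are $k$ and $N$ such that, for all flats $S$ and all polynomials $q$,*
$$|(qp_S^k)(\partial)U(X)|\le C_q(1+|X|)^N,\qquad X\in V_S.\tag{3.2.2.1}$$
*The distribution $D$ is regular if and only if, for some $k$, this holds for all $N\in\mathbb Z$ with constants $C_{q,N}$.*

*The semi-norms of $D$ are bounded linearly in terms of the $C_q$, for given $\mathcal A$, $k$, $N$. In the regular case the denominators depend only on $\mathcal A$ and $k$, and each Schwartz semi-norm of the numerators is bounded linearly in terms of finitely many $C_{q,N}$.*

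**Proof.** — Let $D$ be centered and $k$ large. Then $p_S^k$ kills $D_{S'}$ unless $S\subset S'$, and in that case $|e_X|=1$ on $\nu_{S'}+iV$ for $X\in V_S$. This gives (3.2.2.1). In the regular case we use lemma 3.2.1.1.

For the converse, we show by induction on $d\ge-1$ that $U$ has the required form if it satisfies (3.2.2.1) and is killed by a power of $p_{S'}(\partial)$ for every flat $S'$ of dimension $>d$. For $d=\dim V$ the last condition is empty. For $d=-1$, the $p_{S'}$ have no common zero, so $U=0$ by the Nullstellensatz.

Let $S$ be a flat of dimension $d$. The common zeros of the $p_{S'}$ with $\dim S'>d$ lie on flats of dimension $\le d$. If $L$ is an affine form vanishing on $S$, then $Lp_S$ vanishes on all these flats. By the Nullstellensatz, after increasing $k$, the function $U_S=p_S(\partial)^kU$ is killed by a power of the ideal of $S$. Hence it is a finite sum
$$U_S(X+X')=e^{\langle b_S,X'\rangle}\sum_\beta X'^\beta u_\beta(X),\qquad X\in V_S,\ X'\in V_S^\perp.\tag{3.2.2.2}$$
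Each $u_\beta$ is the restriction to $V_S$ of $q(\partial)U_S$ for some polynomial $q$. So its derivatives are $O((1+|X|)^N)$, and in the second case it is a Schwartz function. Thus $U_S=\check E_S$, where $E_S$ is rapid and supported in $\Gamma_S$.

We now find $D_S$ of the same kind with $p_S^kD_S=E_S$. In the second case $E_S$ has Schwartz densities, and we set $D_S(b)=E_S(b/p_S^k)$, expanded by Leibniz' rule and interpreted as a boundary value.

In the first case it suffices to divide by one affine form $L$ which does not vanish on $S$. On functions of the form (3.2.2.2), $L(\partial)$ is the sum of an operator which lowers the degree in $X'$ and of an operator acting on each $u_\beta$. The latter is a non-zero constant or $\partial_x+c$ with $x\in V_S\setminus\{0\}$. It has a right inverse which increases $N$ by at most one: convolution with a decreasing exponential if $\operatorname{Re}c\ne0$, and integration from $x^\perp$ if $\operatorname{Re}c=0$. We solve by descending degree.

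By the first part of the proof, $U-\sum_{\dim S=d}\check D_S$ satisfies the same hypothesis as $U$, with larger $k$ (and larger $N$ in the first case). It is killed by a power of $p_{S'}(\partial)$ whenever $\dim S'\ge d$, because $p_{S'}$ vanishes on every flat $S\neq S'$ of dimension $d$. The induction hypothesis applies.

All the steps are bounded linear operations, which gives the last assertions. ∎

## 4. Truncated periods

### 4.1. Decomposition along cones

**4.1.1. The sets $[H]_t$.** — Let $\eta$ come from the group $G^\flat$. We embed $H$ diagonally in $\tilde G=G\times G^\flat$, with compatible maximal split tori. Arthur's partition [Ar78, lemma 6.4], for a fixed sufficiently regular parameter, gives
$$\int_{[H]}\varphi=\sum_R\int_{\mathfrak a_R^+}e^{-2\rho_R(Y)}\int_{\Omega_R}\int_{[N_R]}\varphi(ne^Y\omega)\,dn\,d\omega\,dY .$$
Here $R$ runs over the standard parabolic subgroups of $H$, the chamber $\mathfrak a_R^+$ includes the central directions, and $\Omega_R\subset H(\mathbb A)$ is relatively compact and carries a finite measure.

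We subdivide each closed chamber into simplicial cones, each contained in a closed Weyl chamber of $\tilde G$. When we work with one cone, we conjugate $H$ by a Weyl element of $\tilde G(F)$ so that the cone is dominant. Then $N_R$ lies in the minimal standard unipotent radical.

In case (K) we call a dominant vector *diagonal* if its component $(Y',Y'')$ in $V$ satisfies $Y'=Y''$. We refine the subdivision so that the diagonal vectors of each cone form a face. In case (P) no edge is called diagonal.

We choose generators $x_1,\dots,x_r$ of the edges of each cone, and write $y\cdot x=\sum y_ix_i$. The set $[H]_t$ is obtained by restricting to $y\in[0,t]^r$ in every cone.

**4.1.2.** A *conic datum* consists of a parabolic subgroup $Q$ of $G$, of linearly independent dominant vectors $x_1,\dots,x_r\in\mathfrak a_Q$, of a weight $e(y)=\prod_iy_i^{n_i}e^{c_iy_i}$, and of a continuous linear form $\ell$ on $\mathcal T([G]_Q)$. In case (K) we require that the diagonal vectors of the cone spanned by the $x_i$ form a face.

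**Proposition 4.1.2.1.** — *There is a finite family of conic data such that, for all $v\in\mathcal T([G])$ and all $a$,*
$$\int_{[H]_t}v\eta=\sum\int_{[0,t]^r}e(y)\,\ell(\tau_{y\cdot x}v_Q)\,dy+O(e^{-at}).\tag{4.1.2.1}$$
*If $\eta$ is a character of finite order, then $n_i=0$ and $c_i=\rho_G(x_i)-2\rho_H(x_i)$.*

**Proof.** — Suppose first that $\eta=1$, so that we can work in $G$, and fix a cone. Let $Q_i$ be the parabolic subgroup defined by $x_i$, and let $\mathbf c_i$ be the integration over $[N_{Q_i}]$ on functions on $N_0(F)\backslash G(\mathbb A)$. These are commuting projectors. For $A\subset\{1,\dots,r\}$, the product $\prod_{i\in A}\mathbf c_i$ is the constant term along $Q_A=\bigcap_{i\in A}Q_i$. We expand
$$1=\sum_A\ \prod_{i\in A}\mathbf c_i\prod_{j\notin A}(1-\mathbf c_j).$$
For $v'\in\mathcal T([G]_{Q_A})$ we set, with $Y'=\sum_{j\notin A}y_jx_j$,
$$\ell_A(v')=\int_{y_j\ge0}e^{-2\rho_R(Y')}\int_{\Omega_R}\int_{[N_R]}\Big(\prod_{j\notin A}(1-\mathbf c_j)v'\Big)(ne^{Y'}\omega)\,dn\,d\omega\,dy .$$

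Each $\mathbf c_j$ is the product of the constant terms along the maximal parabolic subgroups attached to the simple roots $\alpha$ with $\alpha(x_j)>0$. We apply (2.2.1.3) to these roots, for the index $j$ such that $y_j$ is largest. We find that the integrand decreases faster than any exponential in $Y'$, with bounds continuous on each $\mathcal T_N$. So $\ell_A$ is continuous.

For $i\in A$ the element $e^{x_i}$ commutes with $N_0(\mathbb A)$ modulo $N_{Q_A}(\mathbb A)$. Hence the term of index $A$ is, up to a Jacobian, the conic integral with edges $(x_i)_{i\in A}$, with linear form $\ell_A$ and with the stated $c_i$. The error comes from the region where some $y_j$ with $j\notin A$ exceeds $t$, and it is $O(e^{-at})$. A character of finite order only changes the measure $d\omega$.

In general we apply this to $v\otimes\eta$ on $\tilde G$. The constant terms of $\eta$ are finite under the translations $\tau$. Expanding their translates in exponential monomials gives the weights $e(y)$. ∎

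### 4.2. The set of affine forms

**4.2.1.** Let $\mathcal A_\chi$ be the set of $W$-conjugates of the following forms:

1. the *critical forms* $\langle\lambda,x_i\rangle+c_i$ of the conic data, and $\langle\lambda,x_i\rangle$ for diagonal $x_i$;
2. the forms $\langle\lambda,\alpha^\vee\rangle$ for the roots $\alpha$;
3. a system of equations for each $Z_\gamma$;
4. in case (K), the forms $\langle\lambda,(\varpi,\varpi)\rangle$, where $\varpi$ runs over the fundamental coweights of $G_1$ and a basis of $\mathfrak a_{G_1}$.

Only the third family depends on $\chi$. By 2.2.2 (b), $\Gamma_\gamma$ is the contour of the flat $Z_\gamma$.

Let $\Pi(\lambda)$ be the product of the $\langle\lambda,\alpha^\vee\rangle$ over the indivisible positive roots. A multiplier
$$m=q\,p_S^k\,e_{X+X_0},\tag{4.2.1.1}$$
with $q$ a polynomial and $X_0\in V$, is *admissible* if either $k>\deg\Pi$ and $X\in V_S$, or $k=0$ and $X=0$. Then $m\circ w$ is admissible for the data $w^{-1}S$, $w^{-1}X$, $w^{-1}X_0$.

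### 4.3. A support property

**4.3.1.** Let $C\subset\mathfrak a_Q$ be a face of the cone of one of our conic data. Let $\partial_C$ be the product of the $\partial_x$ over the diagonal edges $x$ of $C$.

**Lemma 4.3.1.1.** — *There is a constant $A$, independent of $\chi$, with the following property. If $u$ has size $T$, if $m$ is admissible and if $Y\in C$ is orthogonal to $X$, then*
$$(\tau_Y\,m^Q\,\partial_Cu_{\chi,Q})(g)=0\qquad\text{for }|Y|>A(T+|X_0|+|g|).$$

**Proof.** — *Case (P).* The support of $m^Q$ projects to the point $(X+X_0)_Q$ of $\mathfrak a_Q$. If the value is non-zero, lemma 2.3.1.1, 2.2.2 (f) and (2.2.1.2) with $\xi=Y$ give
$$\langle H_Q(g)+Y+X+X_0,Y\rangle\ll T|Y| .$$
Since $\langle X,Y\rangle=0$, this bounds $|Y|$ as required.

*Case (K).* Let $\psi\in C_c^\infty([G]_Q)$ be supported near $g$, and let $\psi'$ be its projection on the cuspidal datum dual to that of $u_\chi$. We have to show that $(u_Q,\Psi)=0$ for the Schwartz function $\Psi=\partial_C\tau_{-Y}(m^Q)^\vee\psi'$.

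Write $Q=Q'\times Q''$. Unfolding along the Bruhat decomposition gives the absolutely convergent expression
$$(u_Q,\Psi)=\sum_wk_w(\Psi_P),\qquad k_w(\Phi)=\int_{G_1(\mathbb A)}f(y)\int_{M_{P'}(F)N_w(\mathbb A)\backslash G_1(\mathbb A)}\Phi(x,w^{-1}xy)\,dx\,dy .$$
Here $w$ runs over the minimal representatives of $W^{Q'}\backslash W^{G_1}/W^{Q''}$. The parabolic subgroup $P=P'\times P''\subset Q$ is defined by $M_{P'}=M_{Q'}\cap wM_{Q''}w^{-1}=wM_{P''}w^{-1}$, and $N_w=N_{P'}\cap wN_{P''}w^{-1}$.

Fix $w$. For $\xi=(\xi',\xi'')\in\mathfrak a_P$, set $\xi^w=(w\xi'',w^{-1}\xi')$. This is an orthogonal involution; let $\mathfrak d$ be its fixed space. If $\xi\in\mathfrak a_Q$ is dominant, then $\xi^w$ is $Q$-dominant, by minimality of $w$. A change of the variable $x$ shows that $k_w$ is invariant under $\tau_\zeta$ for $\zeta\in\mathfrak d$. Two applications of (2.2.1.1) show that $k_w$ involves only points at which $Z=H_P$ satisfies
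$$\langle Z,\xi-\xi^w\rangle\ll T|\xi|\qquad\text{for all dominant }\xi\in\mathfrak a_Q.\tag{4.3.1.1}$$

The function $\Psi_P$ is the average over $v\in W^Q$ of
$$\Psi_v=\partial_C\,\tau_{-Y}\,((m\circ v)^P)^\vee\,\psi'_P .$$
On the support of $\Psi_v$ we have
$$Z=Z_0+Y+(v^{-1}(X+X_0))_P,\qquad\langle Z_0,\xi\rangle\ll|g||\xi|\ \text{ for }Q\text{-dominant }\xi\in\mathfrak a_P.\tag{4.3.1.2}$$
In both displays $\ll$ is an upper bound only.

Conditions (4.3.1.1) and (4.3.1.2) confine $Z$ to a bounded set. Indeed, take $\xi\in\mathfrak a_Q$ dominant and regular. Then $\langle Z,\xi\rangle$ is bounded, so $\langle Z,\xi^w\rangle$ is bounded below, and $\xi^w$ is interior to the $Q$-dominant cone of $\mathfrak a_P$. We may therefore insert a compactly supported function of $Z$ equal to $1$ near this set. It makes $\Psi_v$ a Schwartz function, by 2.2.2 (f) and lemma 2.3.1.1.

So $k_w(\Psi_v)$ is defined. By invariance, it vanishes whenever the multiplier which defines $\Psi_v$ contains a factor $\langle\lambda,\zeta\rangle$ with $\zeta\in\mathfrak d$. We use this twice.

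First, we may assume that no diagonal edge of $C$ lies in $\mathfrak d$. Then $C\cap\mathfrak d=\{0\}$. Indeed the two components of a vector of $C\cap\mathfrak d$ are dominant and conjugate by $w$. So they are equal and fixed by $w$, and then $w$ fixes every diagonal edge which occurs in this vector. Thus $|Y-Y^w|\gg|Y|$ on $C$.

Second, we may assume that $v^{-1}X\perp\mathfrak d$. Indeed $\mathfrak d$ has a basis of vectors $\zeta$ such that $\langle\lambda,\zeta\rangle$ belongs to $\mathcal A_\chi$. Either one of these forms divides $p_{v^{-1}S}$, or they all vanish on $v^{-1}S$.

Since $Y+Y^w\in\mathfrak d$ and $vY=Y$, we get $\langle v^{-1}X,Y-Y^w\rangle=2\langle X,Y\rangle=0$. The vectors $-Y$ and $Y^w$ are $Q$-dominant, so (4.3.1.2) gives
$$\langle Z,Y-Y^w\rangle\ge\tfrac12|Y-Y^w|^2-O\big((|g|+|X_0|)|Y|\big).$$
For $|Y|>A(T+|X_0|+|g|)$ this contradicts (4.3.1.1) with $\xi=Y$. ∎

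## 5. The spectral distribution

### 5.1. Bounds for constant terms

In this subsection the implied constants depend on $\chi$ only through $\mathcal A_\chi$ and through the semi-norms mentioned.

**Lemma 5.1.1.1.** — *Let $m$ be admissible.*

1. *There are $N$ and $c$, independent of $m$, such that*
$$\|m^Qu_{\chi,Q}\|_N\ll_{q,k}\|u\|\,(1+|X|)^{\deg\Pi}e^{c|X_0|}.$$
2. *Let $d$ be a $W$-invariant extended multiplier such that each $du_\gamma$ is a Schwartz function on $\Gamma_\gamma$ with values in some $\mathcal T_{N_0}$. Let $X_0=0$ and $k>\deg\Pi$. Then $X\mapsto m^Q(du_\chi)_Q$ decreases rapidly on $V_S$ in a fixed $\mathcal T_N$. The bounds are linear in the Schwartz semi-norms of the $du_\gamma$.*

**Proof.** — Set $B(h)=\Pi^{-1}\sum_w\operatorname{sgn}(w)\,h\circ w$. The ring $\mathbb C[V]$ is free over $\mathbb C[V]^W$ and has dual bases $(q_j)$, $(q_j^*)$ for the pairing $B(hh')$, see [De]. This means that $\sum_jq_j\cdot(q_j^*\circ w)$ is $\Pi$ for $w=1$ and $0$ otherwise. So $m=\sum_jq_jm_j$ with $m_j=B(q_j^*m)$. The $m_j$ are $W$-invariant multipliers, by the Paley-Wiener theorem. Averaging over $W^Q$ we get
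$$m^Qu_{\chi,Q}=\sum_jq_j^Q\,(m_ju_\chi)_Q .$$
The operators $q_j^Q$ are fixed and continuous. So it suffices to bound $m_ju_\chi$.

Fix $Z=Z_\gamma$ and write $\Pi=\Pi'\Pi''$, where $\Pi'$ collects the $n$ factors which vanish on $Z$. Choose $\xi\in V$ with $\Pi'(\xi)\neq0$. On $Z$ we have
$$n!\,\Pi'(\xi)\,\Pi''m_j=\sum_w\operatorname{sgn}(w)\,\partial_\xi^n\big((q_j^*m)\circ w\big).\tag{5.1.1.1}$$
Suppose $k>\deg\Pi$. The term of index $w$ vanishes on $Z$ unless $w^{-1}S\subset Z$, by (3.1.1.1). In that case $|e_{w^{-1}X}|=1$ on $\Gamma_\gamma$. This last equality is trivial when $X=0$.

So, on $\Gamma_\gamma$, the right-hand side and its tangential derivatives of order $\le\deg\Pi''$ are bounded by $(1+|X|)^{\deg\Pi}e^{c|X_0|}$ times a power of $1+|\lambda|$. Since $m_j$ is smooth, Taylor's formula lets us divide by $\Pi''$, and $m_j$ satisfies the same bound. Assertion 1 follows from lemma 2.3.2.1.

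For assertion 2 we insert (5.1.1.1) in $\int_{\Gamma_\gamma}m_j\,du_\gamma$, interpreting $1/\Pi''$ as a boundary value. We get a finite sum of polynomials in $X$ times integrals as in lemma 3.2.1.1, with $p=\Pi''$ and with exponent $k-n\ge\deg\Pi''$. ∎

**Proposition 5.1.2.1.** — *For every $a$ there are $N_a$ and $c_a$ such that, for admissible $m$ and for $Y\in C$ orthogonal to $X$,*
$$\|\tau_Y\,m^Q\partial_Cu_{\chi,Q}\|_{N_a}\ll_{q,k,a}\|u\|\,(1+|X|)^{\deg\Pi}\,e^{c_a|X_0|-a|Y|}.$$
*For $m=1$ the sum over $\chi$ of the left-hand sides satisfies the same bound.*

**Proof.** — Let $u$ have size $T$. We apply lemma 5.1.1.1, with $\partial_C$ absorbed in $q$. Each derivative of the function is bounded at $g$ by
$$\|u\|(1+|X|)^{\deg\Pi}e^{c|X_0|+c'|Y|}\|g\|^N .$$
By lemma 4.3.1.1 it vanishes unless $|Y|\le A(T+|X_0|+|g|)$. We may thus replace $e^{c'|Y|}$ by $e^{-a|Y|}e^{(a+c')A(T+|X_0|+|g|)}$. The factor exponential in $T$ disappears when we decompose a general $u$ as in § 2.1.2. For the last assertion we use 2.2.2 (f) instead of lemma 5.1.1.1. ∎

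### 5.2. Regularization

**Proposition 5.2.1.1.** — *Let $v=u$, or $v=m^Gu_\chi$ with $m$ an extended multiplier. Then $\int_{[H]_t}v\eta$ is a polynomial exponential in $t$, up to $O(e^{-at})$ for all $a$. Its constant term $J(v)$ is a finite linear combination, independent of $v$, of absolutely convergent integrals*
$$\int_{\mathbb R_+^r}\prod_iy_i^{n_i}e^{c_iy_i}\ \ell(\tau_{y\cdot x}\,\partial_Cv_Q)\,dy .\tag{5.2.1.1}$$
*Here $C$ is the cone spanned by the $x_i$, and the forms $L_i=\langle\lambda,x_i\rangle+c_i$ are critical. Moreover $J(u)=\sum_\chi J(u_\chi)$, absolutely.*

**Proof.** — We apply proposition 5.1.2.1 with $k=0$ and $X=0$ to the conjugates of $qe_{X_0}$, and we integrate over $X_0$. We find that $\ell(\tau_Y\partial_Cv_Q)$ decreases faster than any exponential on $C$, for every face $C$. For $v=u$ we use the last assertion of that proposition.

In each diagonal variable of (4.1.2.1) we use the identity
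$$\int_0^te_i(y)\Phi(y)\,dy=(E_i(t)-E_i(0))\Phi(0)+\int_0^t(E_i(t)-E_i(y))\Phi'(y)\,dy,$$
where $E_i$ is a primitive of the weight $e_i$. We obtain integrals over faces $C$ which involve $\partial_Cv_Q$. They can be extended to infinity with an error $O(e^{-at})$. The result is a polynomial exponential whose coefficients are combinations of integrals (5.2.1.1). The last assertion follows from proposition 5.1.2.1. ∎

In case (P) there is no diagonal variable, and $J(v)$ is the limit of the truncated periods.

### 5.3. Existence

**Proposition 5.3.1.1.** — *There is a distribution $D_\chi$, centered for $\mathcal A_\chi$, such that $J(m^Gu_\chi)=D_\chi(m)$ for all extended multipliers $m$. If $d$ is as in lemma 5.1.1.1, then $dD_\chi$ is regular for $\mathcal A_\chi$.*

**Proof.** — Set $U(X)=J(e_X^Gu_\chi)$. By (5.2.1.1) and proposition 5.1.2.1, we may differentiate $U$, and integrate it against measures with finite exponential moments, inside $J$. So it suffices to check the criterion (3.2.2.1) for
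$$(qp_S^k)(\partial)U(X)=J(m^Gu_\chi),\qquad m=qp_S^ke_X,\quad X\in V_S .$$
Since $m^G$ is the average of the $(m\circ w)^Q$, we are reduced to bounding
$$\int_{\mathbb R_+^r}\prod_iy_i^{n_i}e^{c_iy_i}\ \ell(\tau_{y\cdot x}\,m^Q\partial_Cu_{\chi,Q})\,dy .$$

Take $k>\deg\Pi+\sum_i(n_i+1)$. Suppose that $L_i$ does not vanish on $S$. Then it divides $p_S$. It is $W^Q$-invariant and acts on the integrand as $\partial/\partial y_i+c_i$. We take $L_i^{n_i+1}$ out of $m$ and integrate by parts $n_i+1$ times. This replaces the integral over $y_i$ by derivatives at $y_i=0$. There is no boundary term at infinity, by proposition 5.1.2.1 applied with $k=0$ and with $X$ in the role of $X_0$.

After doing so for all such $i$, we have an integral over a face of $C$, in which $m$ is replaced by another admissible multiplier and $\partial_C$ is unchanged. For each remaining edge, $L_i$ vanishes on $S$, so $x_i\perp V_S$. Thus the face is orthogonal to $X$. By proposition 5.1.2.1 the integral is $O(\|u\|(1+|X|)^{\deg\Pi})$. Proposition 3.2.2.1 now gives $D_\chi$.

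The transform of $dD_\chi$ is $J(e_X^Gdu_\chi)$, and we make the same reductions. We have two bounds for $\ell(\tau_Ym^Q\partial_C(du_\chi)_Q)$. Proposition 5.1.2.1, integrated over $X_0$, gives $O((1+|X|)^{\deg\Pi}e^{-a|Y|})$ for all $a$. Lemma 5.1.1.1 gives $O((1+|X|)^{-j}e^{c'|Y|})$ for all $j$, with $c'$ independent of $j$. Their geometric mean shows that the integral decreases rapidly in $X$. So $dD_\chi$ is regular, by proposition 3.2.2.1 and lemma 3.1.3.1. ∎

**5.3.2. Proof of assertion 1 of theorem 1.2.5.1.** — Existence has just been proved, and continuity follows from the bounds in proposition 3.2.2.1. Uniqueness is lemma 3.1.3.1, applied to the union of two sets of affine forms. Equivariance follows from uniqueness, because multipliers commute with right translations. ∎

**Remark 5.3.2.1.** — In case (P), let $q$ be a high power of the product of the critical forms. The integrations by parts above show that $v\mapsto J(qv)$ extends to a continuous linear form $J_q$ on $\mathcal T([G])$. So, away from the critical hyperplanes, $D_\chi$ is the sum of the measures $q(\lambda)^{-1}J_q(u_\gamma(\lambda))\,d\lambda$ on the $\Gamma_\gamma$. These are the expected regularized periods of unitary Eisenstein series. All other terms lie on critical hyperplanes.

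## 6. Spectral expansion

### 6.1. Meromorphic families

In subsections 6.1 and 6.2 the function $u$ is $\mathbf K$-finite. A meromorphic function on an affine subspace is *tame* if its product with some product of affine forms is entire and decreases rapidly on each vertical strip. For a function with values in $\mathcal T([G])$, this is required in some $\mathcal T_N$ depending on the strip.

**Lemma 6.1.1.1.** — *For every $R>0$ there is a $W$-invariant entire function $d$, rapidly decreasing on vertical strips and without zeros in $|\lambda|\le R$, such that all the $du_\gamma$ are tame.*

**Proof.** — We work on $G$ in case (P). In case (K) we work on $G_1$ and take $d(\lambda')d(\lambda'')$ at the end. We may assume that $R$ exceeds all $|z_\pi|$.

Finitely many rank one intertwining operators occur for $\chi$, its conjugate and the given $\mathbf K$-types. By 2.2.2 (g), there is a non-zero even entire function of finite order whose product with each of them is entire of finite order. Dividing it by an even polynomial, we get a function $\delta$ without zeros in a large disc. Let $d_0(\lambda)=\prod_x\delta(\langle\lambda,x\rangle)$, where $x$ runs over the conjugates of the coroots of the cuspidal Levi subgroups. For a suitable product $p_0$ of affine forms, all the $p_0d_0M(w,\lambda)$ are entire of finite order.

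Let $\psi$ be cuspidal. Then $\mathcal E(\lambda)=p_0d_0E(\psi,\lambda)$ is entire [MW94, I.4.10]. Langlands' inner product formula [Ar80, § 4], after division by its linear denominators, gives
$$\|\Lambda^T\mathcal E(\lambda)\|_{L^2([G]^1)}\ll e^{c|T|}\exp(|\lambda|^n)$$
on each vertical strip, with $n$ independent of the strip. Near a given point $g$ the truncation is the identity for some $T$ with $|T|\ll|g|$. The identity of 2.2.2 (e) then gives $\|\mathcal E(\lambda)\|_N\ll\exp(|\lambda|^{n+1})$, as in [La, proposition 6.1].

For general $\psi$, by 2.2.2 (b), $E(\psi,\mu)$ is a sum of derivatives at $\zeta=z\in W^Pz_\pi$ of functions
$$p(\zeta)\,E(\psi_1,\zeta+\mu)=p(\zeta)\,\frac{\mathcal E}{p_0d_0}(\zeta+\mu)$$
with $\psi_1$ cuspidal. These are holomorphic at $\zeta=z$ for general $\mu$. So the factors of $p_0$ which vanish on $z+\mathfrak a_{P,\mathbb C}$ cancel against the numerator. By Leibniz' rule, $E(\psi,\mu)$ becomes entire, with a bound of the same kind, after multiplication by a power of $d_0(z_\pi+\mu)$ and by affine forms.

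We take $d=d_0^j\exp(-\langle\lambda,\lambda\rangle^{2j})$ with $j$ large. ∎

Eisenstein series are holomorphic on the unitary axis. Hence $du_\gamma$ is holomorphic and rapidly decreasing in a tube around $\Gamma_\gamma$. In particular $dD_\chi$ is regular for $\mathcal A_\chi$, by proposition 5.3.1.1.

**Lemma 6.1.2.1.** — *For $v=u_\gamma(\lambda)$, the sum in (4.1.2.1) is equal to $\sum_\kappa\mathcal J_{\gamma,\kappa}(\lambda,t)e^{t\kappa(\lambda)}$. The $\kappa$ are affine functions with real linear part. The $d\,\mathcal J_{\gamma,\kappa}$ are polynomials in $t$ with tame coefficients.*

**Proof.** — Let $x\in\mathfrak a_Q$. The polynomial $\prod_w(s-\langle w\lambda,x\rangle)$ has $W$-invariant coefficients and vanishes at $s=\langle\lambda,x\rangle$. By lemma 2.3.1.1,
$$\prod_w(\partial_x-\langle w\lambda,x\rangle)\,u_\gamma(\lambda)_Q=0 .$$
So $\ell(\tau_{y\cdot x}u_\gamma(\lambda)_Q)$ is a polynomial exponential in $y$, with exponents $\langle w\lambda,x_i\rangle$ in $y_i$. Its coefficients are linear combinations of its derivatives at $y=0$, and the factors are rational functions of $\lambda$ with affine denominators. We multiply by $e(y)$ and integrate over $[0,t]^r$. ∎

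### 6.2. Computation of the densities

**6.2.1. The residues.** — Fix $R$, $d$ and $X$. By lemma 2.3.2.1 and lemma 6.1.2.1, the truncated period of $e_X^Gdu_\chi$ is, up to $o(1)$,
$$\sum_\gamma\sum_\kappa\int d(\lambda)e_X(\lambda)\,\mathcal J_{\gamma,\kappa}(\lambda,t)\,e^{t\kappa(\lambda)}\,d\lambda .\tag{6.2.1.1}$$
Before separating the terms $\kappa$, we have translated $\Gamma_\gamma$ inside $Z_\gamma$ by a small real vector in general position. The integrands are tame. We now move the contours in two steps. In both steps the real part follows a path in general position, and each polar hyperplane it crosses contributes the integral of a residue, which is again tame.

*First step.* As long as $\kappa$ is not constant on the current affine subspace, we move the contour into the region $\operatorname{Re}\kappa<0$. The resulting integral tends to $0$ as $t\to\infty$. We treat each residue in the same way.

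We are left with finitely many integrals over subspaces on which $\kappa$ is constant. Their sum is a polynomial exponential in $t$. Its constant term is obtained by keeping the subspaces on which $\kappa=0$ and setting $t=0$. A polynomial exponential which tends to $0$ has constant term $0$. So this constant term is $J(e_X^Gdu_\chi)$.

*Second step.* On each subspace $S$ that we have kept, we move the contour to $\Gamma_S+s\varepsilon_S$ with $s>0$ small. We treat each new residue in the same way.

For a subspace $S$ which meets the ball $|\lambda|<R$, we define meromorphic functions $\mathcal J_{\chi,S,\beta}$ by requiring, for all entire functions $h$,
$$\sum_\beta\mathcal J_{\chi,S,\beta}\cdot(\partial^\beta h)|_S=\sum_\gamma\ \sum_{\kappa|_S=0}\ \sum_{Z_\gamma=S_0\supset\dots\supset S_j=S}\pm\operatorname{Res}_{S_j}\cdots\operatorname{Res}_{S_1}\big(h\,\mathcal J_{\gamma,\kappa}(\cdot,0)\big).\tag{6.2.1.2}$$
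The inner sum is over the chains of subspaces met in the two steps. The signs are those of the crossings, and the residues are normalized so that Cauchy's formula holds for the measures on the contours. No zero of $d$ interferes with these chains, since they all meet the ball.

**6.2.2. Proof of assertion 2 of theorem 1.2.5.1.** — Let $s\to0$. We have written $(dD_\chi)(e_X)$ as the transform of a distribution which is regular for some finite set of affine forms containing $\mathcal A_\chi$. For $S$ meeting the ball, its term on $S$ is the integral of (6.2.1.2) with $h=de_X$. By lemma 3.1.3.1 this distribution is $dD_\chi$.

But $dD_\chi$ is already regular for $\mathcal A_\chi$, and densities are unique. Hence the total residue along $S$ vanishes unless $S$ is a flat of $\mathcal A_\chi$. When $S$ is a flat, the product of this residue with a power of $p_S$ is smooth on $\Gamma_S$, so it has no pole there.

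If $b$ is supported in the ball, then $D_\chi(b)=(dD_\chi)(b/d)$, which is (1.2.5.1). Take $R$ so large that the ball meets the contours of all the flats. By uniqueness of densities and analytic continuation, the $\mathcal J_{\chi,S,\beta}$ depend neither on $R$ nor on the paths. Since $R$ is arbitrary, the proof is complete. ∎

### 6.3. Absolute convergence for general linear groups

**6.3.1. Proof of theorem 1.3.1.1.** — By [MW89], the exponents $z_\pi$ lie in a finite set. So we can use a single set $\mathcal A$ for all $\chi$.

We use Chaudouard's bound [Ch, theorem 3.9.2.1] for $\mathrm{GL}_n$. There are $l$ and $N$ such that, for every $j$ and every level, there are $c>0$ and a continuous semi-norm with
$$\sum_\psi|E(x,I(\mu,f)\psi,\mu)|^2\le\|x\|^N\|f\|^2(1+|\mu|)^{-j}(1+\Lambda_\pi)^{-j}$$
for $|\operatorname{Re}\mu|<c(1+\Lambda_\pi+|\operatorname{Im}\mu|)^{-l}$. The central component of $\mu$ is included by twisting $f$ and integrating by parts along the center. The bound extends to products of groups: the square root of the left-hand side is a semi-norm in $f$ which is multiplicative on pure tensors, and the Schwartz space of a product is the projective tensor product of the Schwartz spaces.

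In case (K) we write $f$ as a finite sum of convolution products, by the Dixmier-Malliavin theorem. The Cauchy-Schwarz inequality and Cauchy's formula then show that $u_\gamma$ is a Schwartz function on $\Gamma_\gamma$, with values in a fixed $\mathcal T_N$. Its semi-norms are $O((1+\Lambda_\pi)^{-j})$ for all $j$. In case (P) we write $u$ as a finite sum of functions $R(f)u'$ with $u'$ Schwartz, and we pair the previous family with $u'$. These bounds are continuous in $u$, by the uniform boundedness principle.

So proposition 5.3.1.1 applies with $d=1$, and $D_\chi$ is regular. In its proof the first of the two bounds is uniform in $\chi$, and the second is linear in the semi-norms of the $u_\gamma$. Therefore each constant $C_{q,N}$ in (3.2.2.1) is
$$O\Big(\|u\|\sum_{\pi\text{ in }\chi}(1+\Lambda_\pi)^{-j}\Big)\qquad\text{for all }j .$$
These constants are summable over $\chi$, by 2.2.2 (d). The last assertion of proposition 3.2.2.1 gives the summability and the continuity of the numerators. The formula of the theorem is $J(u)=\sum_\chi D_\chi(1)$. For $\mathbf K$-finite $u$ the densities are those of (6.2.1.2), and for general $u$ they are obtained from these by continuity. ∎

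### 6.4. The Jacquet-Rallis trace formula

**6.4.1. Change of truncation.** — We are in case (K), and $\eta$ is a character of finite order. A *gauge* is a function $\sigma\ge0$ on $[H]$ with the following two properties on each cone of § 4.1.1.

- The value $\sigma(ne^{y\cdot x}\omega)$ is the maximum of finitely many affine functions of $y$, with fixed linear parts and with bounded constant terms depending only on $\omega$.
- The function $\sigma$ grows at least linearly on the diagonal face.

The gauge $\max_iy_i$ defines the sets $[H]_t$.

**Lemma 6.4.1.1.** — *Assume that $c_i=\rho_G(x_i)-2\rho_H(x_i)>0$ for all diagonal edges. Let $\sigma$ be a gauge. If $\int_{\sigma\le t}u_\chi\eta=p(t)+o(1)$ for a polynomial exponential $p$, then the constant term of $p$ is $J(u_\chi)$.*

**Proof.** — On a given cone, set
$$F_\omega(y)=e^{-2\rho_R(y\cdot x)}\int_{[N_R]}(u_\chi\eta)(ne^{y\cdot x}\omega)\,dn .$$
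We decompose it according to the subsets $A$, as in proposition 4.1.2.1. In the term of index $A$, let $I\subset A$ be the set of diagonal indices. We factor out $\prod_{i\in I}e^{c_iy_i}$ and use $\Phi(y_i)=\Phi(0)+\int_0^{y_i}\Phi'$ for each $i\in I$. This writes the term as the convolution of a measure $\mu_{\omega,A}$ on $\mathbb R_+^r$ with the measure $e^{c\cdot y}dy$ on $\mathbb R_+^I$. By (2.2.1.3) and proposition 5.1.2.1, all exponential moments of $\mu_{\omega,A}$ are finite, uniformly in $\omega$.

For large $\operatorname{Re}s$, the integral $Z(s)=\int_{[H]}u_\chi\eta\,e^{-s\sigma}$ is therefore a sum of integrals, against $d\mu_{\omega,A}(y')\,d\omega$, of
$$\int_{\mathbb R_+^I}e^{c\cdot y-s\sigma(y'+y)}\,dy .$$
We cut $\mathbb R_+^I$ into the polyhedra on which $\sigma$ is affine, with linear part $\xi$ say. The integral over each of them continues meromorphically in $s$. Its poles satisfy $c\cdot v=s\,\xi\cdot v$ for an extreme ray $v$ of the recession cone, and these rays belong to a fixed finite set. Away from the poles it grows at most exponentially in $y'$, since the vertices are $O(1+|y'|)$.

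As $c\cdot v>0$, there is no pole at $s=0$. The sum of the values at $s=0$ is $\prod_{i\in I}(-1/c_i)$, by analytic continuation in $c$ from the region where all $c_i<0$. Thus $Z$ is meromorphic, it is holomorphic at $0$, and $Z(0)$ does not depend on $\sigma$.

On the other hand $Z(s)=s\int_0^\infty e^{-st}(p(t)+o(1))\,dt$. Letting $s\to0^+$ in the continued expression shows that $Z(0)$ is the constant term of $p$. We compare with the gauge $\max_iy_i$. ∎

**6.4.2. Proof of corollary 1.3.1.2.** — Let $E/F$ be a quadratic extension and $G_1=\mathrm{Res}_{E/F}(\mathrm{GL}_n\times\mathrm{GL}_{n+1})$. Here $H=H_1\times H_2$, with $H_1=\mathrm{Res}_{E/F}\mathrm{GL}_n$ and $H_2=\mathrm{GL}_n\times\mathrm{GL}_{n+1}$, and $\eta$ is a quadratic character of $[H_2]$.

The two components $Y_1,Y_2$ of a diagonal vector $Y\neq0$ are conjugate in $G_1$, so $Y_1=(y_1,\dots,y_n)$ is non-zero. We have $\rho_{G_1}(Y_2)=2\rho_{H_2}(Y_2)$. Moreover $\rho_{G_1}(Y_1)-2\rho_{H_1}(Y_1)$ is a positive multiple of $\sum|y_i|$. So the hypothesis of lemma 6.4.1.1 holds.

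Let $F(\cdot,T)$ be Arthur's characteristic function for $\mathrm{GL}_{n+1}$ over $E$. By [BPCZ, theorem 1.2.4.1], the integral
$$\int_{[H_1]}F(h_1,T)\int_{[H_2]}K_{f,\chi}(h_1,h_2)\,\eta(h_2)\,dh_2\,dh_1$$
is asymptotic to a polynomial exponential in $T$, whose purely polynomial part is the constant $I_\chi(f)$. We take $T=tT_0$, where $T_0$ is dominant, regular, and outside the kernels of the non-zero exponents.

For large $t$, the condition $F(h_1,tT_0)=1$ means that the Harder-Narasimhan polygon of $\operatorname{diag}(h_1,1)$ lies below the polygon of $tT_0$, both being normalized to total degree zero; see [Ch18]. This reads $\sigma\le t$, where $\sigma$ is the largest ratio of the ordinates of this polygon to those of $T_0$.

On a piece of Arthur's partition, the Harder-Narasimhan slopes of $ne^Y\omega$ are those of $\omega$ translated by $Y$. The $k$-th ordinate is the largest sum of $k$ normalized slopes. So $\sigma$ is a maximum of affine functions of the required kind, and it grows linearly in $Y_1$. It is therefore a gauge, and lemma 6.4.1.1 gives $I_\chi(f)=J(K_{f,\chi})$. ∎
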